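\documentclass{amsart}

\usepackage{fullpage}
\usepackage{amssymb}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Mat}{Mat}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
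\newcommand{\EE}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\B}{\mathfrak B}
\newcommand{\m}{\mathfrak m}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bM}{\overline M}
\newcommand{\bpsi}{\overline\psi}
\newcommand{\bk}{\overline\kappa}
\newcommand{\bT}{\mathbf T}

\title[\'Etale cohomology, simple zeroes, $p$-adic $L$-functions]{\'Etale cohomology, simple zeroes, and twists of $p$-adic $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\chi$ be an even Artin character of a totally real number field.
De Jeu and Navilarekallu bounded the coranks of certain \'etale cohomology groups
by the order of vanishing of the $p$-adic $L$-function of $\chi$, and conjectured
that their bound is an equality. Suppose that $p$ is odd and prime to the degree of
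the normal closure of the field cut out by $\chi$. We prove the conjecture, at all points of the
domain simultaneously, for the twists of $\chi$ by a set of Dirichlet characters of order $p$ of
natural density one. For irreducible $\chi$ over $\Q$ we show that almost all
of these twists have only simple non-trivial zeroes, although the number of such zeroes is unbounded.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a totally real number field, $p$ an odd prime, and $\chi$ an even Artin character of $G_k$,
realized on a lattice $M$ over the valuation ring $\OO_E$ of a finite extension $E$ of $\Q_p$.
We write the $p$-cyclotomic character as $\omega\cdot(1+p)^\kappa$, where $\omega$ is the
Teichm\"uller character and $\kappa$ takes values in $\Z_p$. Let $\B_k$ be the open disc of those $e$ in $\C_p$ for
which $\exp(e\kappa(g)\log(1+p))$ converges for all $g$ in $G_k$. If $p\nmid[k:\Q]$ then $\B_k$ equals
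\[
\B=\{e \text{ in }\C_p\text{ with } |e|_p<p^{(p-2)/(p-1)}\}\,.
\]
Put $W=M\otimes\Q_p/\Z_p$, and for $e$ in $\B_k\cap E$ let $W\langle e\rangle$ be its twist by $(1+p)^{e\kappa}$.
For a finite set $S$ of primes of $k$ that contains the primes above $p$ and those where $\chi$ ramifies, put
\[
r_i(e,\chi)=\corank_{\OO_E}H^i(\OO_{k,S},W\langle1-e\rangle)\,,\qquad
\nu(e,\chi)=\ord_{s=e}L_{p,S}(s,\chi,k)\,,
\]
with $L_{p,S}$ the $S$-truncated $p$-adic $L$-function. The main theorem of de Jeu and Navilarekallu
\cite[Theorem~1.8]{dJN} states that
\begin{equation}\label{ineq}
\min(1-r_0,\nu)\le r_2-r_0\le\nu\,.
\end{equation}
It also states that the cohomology groups are finite when $r_0=\nu=0$, and that then $H^2$ is trivial and
\begin{equation}\label{value}
|L_{p,S}(e,\chi,k)|_p^{[E:\Q_p]}=
\frac{\#H^0(\OO_{k,S},W\langle1-e\rangle)}{\#H^1(\OO_{k,S},W\langle1-e\rangle)}\,.
\end{equation}
(They treat $p=2$ as well, assuming a form of the main conjecture that has since been proved by
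Kurihara \cite[Theorem~4.1]{Kur}.) They expect the upper bound in~\eqref{ineq} to be the truth.

\begin{conjecture}[{\cite[Conjecture~1.9]{dJN}}]\label{conj}
One has $\nu(e,\chi)=r_2(e,\chi)-r_0(e,\chi)$ for all $e$.
\end{conjecture}

This is a form of the semisimplicity conjecture for Iwasawa modules. At $e=0$ it is the conjecture of
Gross \cite{Gro} on the order of the trivial zero, which is known for Dirichlet characters \cite{Gre,FG} and in
some further cases by transcendence theory (see \cite{Mak}). At other points it follows from~\eqref{ineq} when the
zero is simple. Simplicity can be verified numerically for a given character, and it is automatic when there is at most
one zero, but no general method to exclude multiple zeroes is known.

In this paper we show that the upper bound in~\eqref{ineq} is an equality for almost all twists of~$\chi$.
Let $\Psi(X)$ be the set of all Dirichlet characters of order $p$ and conductor at most $X$. They are even, and
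we view them as characters of $G_\Q$ and of its subgroups. We say that a statement holds for \emph{almost all} $\psi$
if the proportion of $\psi$ in $\Psi(X)$ for which it holds tends to $1$ as $X\to\infty$.

\begin{theorem}\label{mainthm}
Let $k$ be a totally real number field and $\chi$ an even Artin character of $G_k$. Let $p$ be an odd prime
that does not divide the degree over $\Q$ of the normal closure of the field cut out by $\chi$.
Then for almost all $\psi$ we have
\[
\nu(e,\chi\psi)=r_2(e,\chi\psi)-r_0(e,\chi\psi)
\]
for all $E$, all $S$ and all $e$ in $\B_k\cap E$.
\end{theorem}

For a given $\chi$ this excludes only finitely many $p$. There is no hypothesis on $\mu$-invariants or on trivial
zeroes, and the exceptional set of $\psi$ does not depend on $e$.
The theorem will follow by induction to $\Q$ from a more precise result. For an even Artin character $\chi$ of $G_\Q$ let $L_p(s,\chi)$ be
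the usual $p$-adic $L$-function, and let $z(\chi)$ be the multiplicity of the trivial character in the
restriction of $\chi\omega^{-1}$ to a decomposition group at $p$.

\begin{theorem}\label{simplethm}
Let $\chi$ be an irreducible even Artin character of $G_\Q$, possibly trivial, and $p$ an odd prime that does not divide the order
of the image of the corresponding representation. Let $Z$ be a finite subset of $\B\setminus\{0\}$. Then the following hold.
\begin{enumerate}
\item For almost all $\psi$, every zero of $L_p(s,\chi\psi)$ in $\B\setminus\{0\}$ is simple and lies outside $Z$.
\item For almost all $\psi$ we have $\ord_{s=0}L_p(s,\chi\psi)=z(\chi\psi)$.
\item For every $c$, the set of $\psi$ for which $L_p(s,\chi\psi)$ has at least $c$ distinct zeroes in
$\B\setminus\{0\}$ has positive lower density.
\end{enumerate}
\end{theorem}

Part~(3) shows that part~(1) cannot be obtained by bounding the number of zeroes. As far as we know, part~(1) is new
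already for trivial $\chi$, where it concerns Kubota--Leopoldt functions.

\begin{remark}
We do not prove Conjecture~\ref{conj} for every character; that would include Gross's conjecture, which remains open.
Nor do we treat $p=2$ or the primes that divide the order of the Galois group. Our hypothesis on $p$ is used
to describe the local cohomology, and to separate a residual representation from its Tate dual.
\end{remark}

The closest earlier results are those of Smith \cite{Smi} on $p^\infty$-Selmer groups in families of twists of degree $p$, and of
Koymans and Pagano \cite{KP} on class groups of cyclic fields of degree $p$. They concern the twists of one
fixed Galois module, which in our situation means one fixed $e$. The zeroes of $L_p(s,\chi\psi)$ move
with $\psi$, so Conjecture~\ref{conj} requires control of a presentation matrix as a function of $e$.
We take from Smith's work the division of the family into boxes, and the idea of varying
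several suitably chosen primes so that an alternating sum becomes a Frobenius symbol. Our matrix is of the kind that arises
from Koch's presentation of Galois groups (see \cite{Mor}). That iterated differences of the values of a group ring element are
highly divisible by $p$ is used for other purposes in \cite{BT}, which follows work of OpenAI.
Random matrices as a model for Iwasawa modules were proposed in \cite{EJV}.

The sections are arranged as follows. In Section~\ref{presentation} we express $L_p(s,\chi\psi)$ as the determinant
of a matrix with one block of rows and columns for each prime in the conductor of $\psi$.
In Section~\ref{families} we divide $\Psi(X)$ into boxes. In Section~\ref{equi} we show that each $p$-adic digit of
the matrix contains a part that is equidistributed, given the earlier digits. In Section~\ref{first} we use the first digit to
reduce to a matrix of bounded size. In Section~\ref{proofs} we show that the later digits separate multiple zeroes,
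and prove both theorems.

\section{A presentation of the cohomology groups}\label{presentation}

\begin{notation}\label{notation}
Until the proof of Theorem~\ref{mainthm}, $\chi$ and $p$ are as in Theorem~\ref{simplethm}, and $K$ is the field cut out by $\chi$.
As $G=\Gal(K/\Q)$ has order prime to $p$, the ring $\Z_p[\chi]$ is unramified and $\chi$ is realized on a lattice
$M$ over it. If $\F$ is the residue field and $\bM=M/pM$, then $\F_p[G]\to\End_\F(\bM)$ is surjective.
A star denotes the $\F$-dual.

Fix a primitive $p$-th root of unity $\zeta$, and put $\pi=\zeta-1$ and $\OO=\Z_p[\chi,\zeta]$, so that $p$ lies in $\pi^2\OO$.
For a character $\psi$ with values in $\mu_p$ we write $\psi=\zeta^{\bpsi}$, and $\bk$ denotes $\kappa$ modulo $p$.
We let $G_\Q$ act on $\Lambda=\OO[[T]]$ through $(1+T)^\kappa$, and embed $\Lambda$ into $R=\OO[[u]]$ by $T=\pi u$.
The maximal ideal of $R$ is $\m=(\pi,u)$. The substitution
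\[
u=((1+p)^{1-s}-1)/\pi
\]
identifies $\B$ with the open unit disc, and $s=0$ with $u_0=p/\pi$.

For a finite set $Q$ of primes congruent to $1$ modulo $p$, let $K_Q$ be the maximal extension of $K$ that is unramified outside
$Q\cup\{p,\infty\}$. We write $C(Q,A)$ for the complex of continuous cochains of $\Gal(K_Q/\Q)$ with values in $A$, $H^i(Q,A)$ for
its cohomology, and $\Sh^i(A)$ for the kernel of $H^i(\emptyset,A)\to H^i(\Q_p,A)$.
These groups are the $G$-invariants of the corresponding groups over $K$. So the theorems of Poitou and Tate
\cite[Chapter~VIII]{NSW} apply to them, with local terms at $Q\cup\{p\}$.
\end{notation}

Fix a finite set $\cQ$ of primes congruent to $1$ modulo $p$. For $q$ in $\cQ$ fix a decomposition group $G_q$, a Frobenius
element $\sigma_q$ in it, and an element $\tau_q$ that generates a Sylow pro-$p$-subgroup of its inertia group.
Let $t_q=\tau_q(q^{1/p})/q^{1/p}$, and let $\psi_q$ be the character of order $p$ and conductor $q$ with $\psi_q(\tau_q)=\zeta$.
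Let $\Delta$ be the Galois group of the field cut out by $\bk$ and all $\psi_q$, and put $\bT=M\otimes\Lambda[\Delta]$ with
the diagonal action of $G_\Q$.

The submodule $M_q=M^{G_q}$ has a $G_q$-stable complement in $M$, which contributes nothing to the local cohomology. On
$N_q=M_q\otimes\Lambda[\Delta]$ the group $G_q$ acts through its maximal pro-$p$-quotient, which has the single relation
$\sigma_q\tau_q\sigma_q^{-1}=\tau_q^q$ \cite[\S VII.5]{NSW}. Hence the cohomology of $G_q$ in $\bT$ is computed by
\begin{equation}\label{local}
N_q\xrightarrow{\ (\tau_q-1,\ \sigma_q-1)\ }N_q\oplus N_q\longrightarrow N_q\,,
\qquad (x,x')\mapsto\Bigl(\sigma_q-\sum_{i=0}^{q-1}\tau_q^i\Bigr)x-(\tau_q-1)x'\,,
\end{equation}
a cocycle corresponding to its values at $\tau_q$ and $\sigma_q$.

The maximal abelian pro-$p$-quotient of $G_p$ has a basis $g_1,g_2$, where $g_1$ lies in the inertia group and $\kappa(g_1)=1$, and
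$g_2$ is the Artin symbol of $p$, so that $\kappa(g_2)=0$. Let $N_p$ be the free module $(M\otimes\omega^{-1})^{G_p}\otimes\Lambda[\Delta]$,
viewed as a $G_p$-submodule of $\bT(-1)$. By local duality, $H^2(\Q_p,\bT)=N_p/(g_1-1,g_2-1)N_p$.

\begin{lemma}\label{complex}
The complex $C(\cQ,\bT)$ is represented by a complex of finitely generated free $\Lambda[\Delta]$-modules
\[
P^0\longrightarrow P^1=B^1\oplus\bigoplus_{q\in\cQ}N_q\xrightarrow{\ \partial\ }P^2=B^2\oplus N_p\oplus\bigoplus_{q\in\cQ}N_q
\]
with the following properties.
\begin{enumerate}
\item Localization at $q$ is represented by a map to~\eqref{local} that is the projection in degree two, and is
$(\res_q,\ev_q)$ in degree one, where $\res_q$ is the projection and $\ev_q:P^1\to N_q$ is linear.
\item The projection $P^2\to N_p$ induces localization at $p$ in degree two. The $N_p$-component of $\partial$ is
$(g_1-1)f_1+(g_2-1)f_2$ for linear maps $f_i:P^1\to N_p$.
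\item Let $Q\subseteq\cQ$. After a base change under which $\tau_q$ becomes $1$ for all $q$ outside $Q$, omitting the summands $N_q$ for those $q$ gives a
subcomplex that represents $C(Q,\cdot)$.
\item Modulo the maximal ideal, $P^0$, $B^1$ and $B^2$ become $H^0(\emptyset,\bM)$, $H^1(\emptyset,\bM)$ and $\Sh^2(\bM)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complex $C(\cQ,\bT)$ is perfect and compatible with base change \cite[Proposition~1.6.5]{FK}.
Start with its minimal free model, which lies in degrees $0,1,2$, and choose maps to the complexes~\eqref{local}.
Lift $P^2\to H^2(\Q_p,\bT)$ to $N_p$. The resulting map $P^2\to N_p\oplus\bigoplus N_q$ is surjective by Nakayama's lemma and the
Poitou--Tate sequence, because $\bM^*(1)$ is odd and so has no invariants.
Let $h$ be the minimal number of generators of the cokernel of $\bigoplus\res_q$. Add an acyclic free complex of rank $h$ in degrees $1$ and $2$,
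mapped to the local complexes in such a way that $\bigoplus\res_q$ becomes surjective. Let $B^1$ and $B^2$ be the kernels of the two
surjections, and choose splittings. This gives~(1), and~(2) follows since $P^1$ is free.

If $\tau_q=1$ then the quotient of~\eqref{local} by its unramified part consists of the first summand in degree one and the
term in degree two. So~(3) is the localization triangle. By construction the rank of $B^1$ is the dimension of the kernel of $\bigoplus\res_q$ on
$H^1(\cQ,\bM)$, which is $H^1(\emptyset,\bM)$. Now~(4) follows from~(3) with $Q=\emptyset$.
\end{proof}

We write $e_q:N_q\to P^1$ for the inclusion. Modulo the maximal ideal, $\partial$ takes values in $B^2$ and vanishes on $B^1$.

Let $\psi=\zeta^{a_0\bk}\psi_{q_1}\cdots\psi_{q_r}$ with $a_0$ in $\F_p$, $r\ge1$, and distinct $q_i$ in $\cQ$. We also write $\psi$ for
the induced maps from $\Lambda[\Delta]$ and $R[\Delta]$ to $R$. Under this map $g_1$ and $g_2$ act on $N_p$ as $\psi(g_1)(1+\pi u)/(1+p)$ and $\psi(g_2)$.
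If $\psi$ is non-trivial on $G_p$ put $\alpha_j=(g_j-1)/\pi$ in $R$. Otherwise $g_1-1=\pi(u-u_0)/(1+p)$ and $g_2-1=0$, and we put
$(\alpha_1,\alpha_2)=(1,0)$. Using the base change by $\psi$, define a matrix over $R$ by
\begin{equation}\label{matrix}
\begin{gathered}
D_\psi:\ B^1\oplus\bigoplus_{i=1}^rN_{q_i}\longrightarrow B^2\oplus N_p\oplus\bigoplus_{i=1}^rN_{q_i}\,,\\
D_\psi=\Bigl(\partial_{B^2}\,,\ \ \alpha_1f_1+\alpha_2f_2\,,\ \ \frac{\sigma_{q_i}-1}{\pi}\res_{q_i}-\ev_{q_i}\Bigr)\,.
\end{gathered}
\end{equation}
It is the differential in Lemma~\ref{complex}(3) for $Q=\{q_1,\dots,q_r\}$, with each row outside $B^2$ divided by $\pi$ or by $g_1-1$.

The maximal ideal of $\Lambda[\Delta]$ maps into $\pi R$. Therefore $D_\psi$ reduces modulo $\pi$ to a matrix
$\beta_\psi=\beta_0+u\beta_1$, where $\beta_0,\beta_1:\cX\to\cY$ are maps of $\F$-vector spaces. Its $i$-th row is
\begin{equation}\label{betarow}
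(\bpsi(\sigma_{q_i})+u\bk(\sigma_{q_i}))\res_{q_i}-\ev_{q_i}\,,
\end{equation}
and the reductions of $\partial_{B^2}$, $f_j$ and $\ev_q$ depend neither on $\psi$ nor on $u$.

If $\chi\ne1$ then $P^0=0$, and $D_\psi$ is square because the Euler characteristic of an even module is zero. In this case we put
$D'_\psi=D_\psi$, $\cX'=\cX$ and $\cZ=0$.

If $\chi=1$ then $P^0$ and $B^1$ have rank one and $B^2=N_p=0$. The image of $P^0$ is generated by $\pi w$, where $w$ has coordinate $1$
at every $q_i$. We let $D'_\psi$ be the square matrix obtained by omitting the column of $q_1$, and $\cX'\subset\cX$ the corresponding hyperplane.
We choose the splitting in Lemma~\ref{complex} so that $e_q(1)$ reduces to $\bpsi_q$. Then $\cX$ has basis
$\bk,\bpsi_{q_1},\dots,\bpsi_{q_r}$, and $\ev_q(x)=x(\sigma_q)$. We let $\cZ$ be the span of $\bpsi$ and $\bk$.
From~\eqref{betarow} we find
\begin{equation}\label{Z}
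\beta_0\bpsi=0\,,\qquad \beta_0\bk=-\beta_1\bpsi\,,\qquad\beta_1\bk=0\,,\qquad\text{so that}\quad\beta_0\cZ=\beta_1\cZ\,.
\end{equation}

\begin{proposition}\label{detprop}
The functions $L_p(s,\chi\psi)$ and $(u-u_0)^{z(\chi\psi)}\det D'_\psi$ have the same zeroes in $\B$, with the same multiplicities.
\end{proposition}

\begin{proof}
The number $z(\chi\psi)$ is the rank of $N_p$ if $\psi$ is trivial on $G_p$, and is zero otherwise. So, up to a power of $\pi$ and a unit, the second
function is the determinant of the complex $C(\{q_1,\dots,q_r\},\bT\otimes_\psi R)$. At a point where that complex has finite cohomology,
the absolute value of the determinant is its multiplicative Euler characteristic, normalized as in~\eqref{value}.
Let $S$ consist of $p$, the $q_i$ and the primes that ramify in $K$. By the localization triangle, passing to the cohomology of $\OO_{\Q,S}$ multiplies the
determinant by the Euler factors at the added primes. The same happens on passing from $L_p$ to $L_{p,S}$, as the Euler factors
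at the $q_i$ are trivial. Hence by~\eqref{value} the ratio of the two functions has constant absolute value at
all but finitely many algebraic points of $\B$.
\end{proof}

The maps $\ev_a$ evaluate cocycles at Frobenius elements. We shall need a similar description of the rows of $\beta_0$ as
functions of the column. In the next lemma everything is reduced modulo the maximal ideal.

\begin{lemma}\label{dual}
Let $Q\subseteq\cQ$, and let $\eta:\Delta\to\F_p$ be a homomorphism that is non-zero on $G_p$. For linear forms $v_0$, $v_p$, $v_q$ on
$B^2$, $N_p$, $\bM_q$ put
\[
\Phi=v_0\circ\partial+v_p\circ(\eta(g_1)f_1+\eta(g_2)f_2)+\sum_{q\in Q}v_q\circ\ev_q\,.
\]
If $\Phi$ vanishes on $B^1$ then there is a class $y$ in $H^1(Q,\bM^*(1))$ with $y(\tau_q)=\pm v_q\otimes t_q$ for $q$ in $Q$, and with
\[
\Phi(e_a(x))\otimes t_a=\pm\langle y(\sigma_a),x\rangle\qquad\text{for all $a$ in $\cQ\setminus Q$ and $x$ in $\bM_a$}\,.
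\]
The signs are universal, and $y\ne0$ unless $v_0$, $v_p$ and all $v_q$ vanish.
\end{lemma}

\begin{proof}
On a cocycle $x$, the map $\eta(g_1)f_1+\eta(g_2)f_2$ is the $p$-component of the Bockstein map for the first order deformation by $\eta$,
hence equals $\pm(\eta\cup x)_p$. So on cocycles that are unramified at $Q$, the form $\Phi$ is the sum of the local pairings
with $y_p=\pm\eta\cup v_p$ at $p$, and with classes of residue $\pm v_q\otimes t_q$ at the $q$ in $Q$.
As $\Phi$ vanishes on $H^1(\emptyset,\bM)$, the Poitou--Tate sequence gives a global class $y'$ with this localization at $p$ and these residues.

By reciprocity, the sum of $\Phi$ and the pairings with $y'$ at all $a$ in $\cQ\setminus Q$ vanishes on the cocycles in
$B^1\oplus\bigoplus_{a\notin Q}\bM_a$. On this space it therefore equals $v'\circ\partial$ for a form $v'$ on $B^2=\Sh^2(\bM)$.
This form corresponds to a class $y''$ in $\Sh^1(\bM^*(1))$, and the connecting map $\partial\circ e_a$ is dual to localization at $a$.
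So we may take $y=y'\pm y''$.

If $v_p\ne0$ then $y_p\ne0$, because $\bM^*(1)$ is a semisimple $G_p$-module. If $v_p$ and all $v_q$ vanish we take $y'=0$ and $v'=v_0$.
The last statement follows.
\end{proof}

\section{Families of twists}\label{families}

\begin{notation}
Let $X$ be large and $\ell=\log\log X$. A prime $q$ is \emph{small} if $\log\log q\le\ell^{1/2}$.
We divide the numbers greater than $\exp\exp\ell^{1/2}$ into consecutive \emph{intervals} $(y,(1+1/\log X)y]$, and call $\log\log y$ the \emph{level}
of such an interval and of the primes in it. A prime is \emph{low} if its level is in $[\ell/6,\ell/3]$, and
\emph{high} if it is in $[2\ell/3,5\ell/6]$. It is \emph{split} if it splits completely in $K'=K(\mu_{p^2})$.
We put $K''=K'(p^{1/p})$. Implied constants may depend on $\chi$, $p$, and any parameter that is fixed before $X$ tends to infinity.
\end{notation}

We first choose the decomposition groups so that the Frobenius elements themselves, and not only their conjugacy classes, are equidistributed.

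\begin{lemma}\label{cheb}
For each $X$ the groups $G_q$ can be chosen so that the following holds, for every fixed $n$, when $X$ is large.
Let $I=(y,(1+1/\log X)y]$ be an interval with $y\le X$. Let $L\supseteq K''$ be Galois over $\Q$, with $[L:K'']$ dividing $p^n$
and with discriminant $d_L$ satisfying $\log|d_L|\le\exp(-\ell^{1/2}/2)\log y$. Then for every $s$ in $\Gal(L/\Q)$ the proportion of the primes $q$ in $I$
with $\sigma_q|_L=s$ is $[L:\Q]^{-1}+O(\exp(-\ell^4))$.
\end{lemma}

\begin{proof}
For Galois $L$ of bounded degree, and $x$ greater than a fixed power of $|d_L|$, the main theorem of \cite{TZ} counts the primes up to $x$ with Frobenius in a given conjugacy class.
The result is the expected main term, plus a term $O(x^{\beta})$ if $\zeta_L$ has an exceptional zero $\beta$, with relative error
\[
O\bigl(\exp(-c\log x/\log|d_L|)+\exp(-c\sqrt{\log x})\bigr)
\]
for some $c>0$. An exceptional zero is real and simple, hence is a zero of the zeta function of a subfield of degree at most two \cite[Theorem~3]{Sta}.
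As $[L:K'']$ is odd, this subfield lies in $K''$, so $\beta$ is bounded away from $1$. This proves the statement for conjugacy classes.

Now choose the places above the primes independently and uniformly at random. By Hoeffding's inequality, the count for a given triple $(I,L,s)$
differs from its mean by more than $y^{2/3}$ with probability at most $2\exp(-y^{1/3})$. The number of fields of bounded degree grows at most polynomially with
the discriminant \cite{Sch}, so there are only $y^{o(1)}$ pairs $(L,s)$ for each $I$. Hence for fixed $n$ and large $X$ some choice works
for all triples. Finally we let $n$ tend to infinity slowly with $X$.
\end{proof}

We keep such a choice from now on. For $\psi$ in $\Psi(X)$ let $Q(\psi)$ be the set of primes other than $p$ that divide its conductor, and $Q_0(\psi)$
the set of small primes in $Q(\psi)$.

\begin{lemma}\label{typical}
There is an $\varepsilon_0>0$ such that almost all $\psi$ in $\Psi(X)$ have the following properties.
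\begin{enumerate}
\item We have $\#Q(\psi)\le2\ell$ and $\#Q_0(\psi)\le\ell^{2/3}$, and the conductor is at most $X(1+1/\log X)^{-2\ell}$.
No interval contains two primes of $Q(\psi)$, and at most $\ell^{2/3}$ of these primes have their level in any segment of length $2\ell^{1/2}$.
\item The set $Q(\psi)$ contains at least $\varepsilon_0\ell$ low split primes, at least $\varepsilon_0\ell$ high split primes, and at least $\varepsilon_0\ell$
high primes $q$ that split completely in $K$ and have $\bk(\sigma_q)\ne0$.
\item Every non-zero class in $H^1(Q_0(\psi),\bM)$ or $H^1(Q_0(\psi),\bM^*(1))$, other than the multiples of $\bk$ when $\chi=1$, is non-zero
at $\sigma_q$ for some high split prime $q$ in $Q(\psi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conductors are the numbers $n$ and $p^2n$, with $n$ a product of distinct primes congruent to $1$ modulo $p$, and each prime factor
allows $p-1$ local characters. It is classical that $\#\Psi(X)\sim cX$ for some $c>0$ (see \cite{Wri}).
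For a non-negative multiplicative function $f$, supported on square-free numbers and bounded at the primes, one has \cite[Theorem~01]{HT}
\begin{equation}\label{HR}
\sum_{n\le x}f(n)\ll\frac{x}{\log x}\exp\Bigl(\sum_{q\le x}\frac{f(q)}q\Bigr)\,.
\end{equation}
For a set $\mathcal P$ of primes $q\le X$ congruent to $1$ modulo $p$ put $\mu(\mathcal P)=\sum_{q\in\mathcal P}(p-1)/q$.
By~\eqref{HR}, for $0\le t\le2$ the mean of $t^{\#(Q(\psi)\cap\mathcal P)}$ is $O(\exp((t-1)\mu(\mathcal P)))$.
Taking $t=2$ gives the bounds for the numbers of primes in~(1), as all segments are covered by considering $O(\ell^{1/2})$ segments of twice the length.
Taking $t=1/2$ gives~(2), since $K(\mu_p)\ne K'$. The proportion of $\psi$ with two primes in one interval is
$O(\sum_I(\sum_{q\in I}1/q)^2)=o(1)$, and the bound for the conductor follows from $\#\Psi(X)\sim cX$.

The group $\Gal(K'/\Q)$ is the product of a group of order $p$, which acts trivially on $\bM$ and $\bM^*(1)$, and a group of order prime to $p$.
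So each class in~(3) has non-zero restriction to $K'$. Fix the component $\psi_0$ of $\psi$ at $p$ and the small primes, subject to~(1), and let
$n_0$ be its conductor. There are $\exp(O(\ell^{2/3}))$ classes. By Lemma~\ref{cheb}, the set $\mathcal P$ of high split primes at which a given class is non-zero
has $\mu(\mathcal P)\gg\ell$. By~\eqref{HR}, the number of $\psi$ with component $\psi_0$ and no prime in $\mathcal P$ is
$O(Xn_0^{-1}\exp(-\ell^{1/2}-\mu(\mathcal P)))$. As $\sum_{\psi_0}n_0^{-1}\ll\exp(\ell^{1/2})$, this proves~(3).
\end{proof}

\begin{definition}\label{box}
Fix a character $\psi_0$ with values in $\mu_p$ that is ramified only at $p$ and at small primes. Fix also distinct intervals $I_i$,
elements $s_i$ of $\Gal(K''/\Q(\mu_p))$, and primitive $p$-th roots of unity $t_i$.
Let $\cQ_i$ be the set of primes $q$ in $I_i$ with $\sigma_q|_{K''}=s_i$, and for such $q$ choose $\tau_q$ with $t_q=t_i$.
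The set of characters $\psi_0\prod_i\psi_{q_i}$ with $q_i$ in $\cQ_i$ is called a \emph{box}, provided that it contains a character with
the properties in Lemma~\ref{typical}. The indices $i$ are its \emph{free positions}. Two of them are \emph{distant} if their levels differ by more than $\ell^{1/2}$.
We treat each small prime $q\ne p$ at which $\psi_0$ ramifies as a further position, with $\cQ_i=\{q\}$ and $\psi_0(\tau_q)=\zeta$.
\end{definition}

The boxes are disjoint subsets of $\Psi(X)$, and almost all $\psi$ lie in one of them. For a free position we have $\#\cQ_i\ge\exp(\ell^4)$.
For each box we fix one complex as in Lemma~\ref{complex}, with $\cQ=\bigcup\cQ_i$.
The space $\bM_i=\bM_{q_i}$ and the number $\bk(\sigma_{q_i})$ depend only on the position $i$. Since $p^{1/p}$ lies in $K''$, the restriction of $\psi$ to $G_p$ is
constant on the box, and so are $\alpha_1$ and $\alpha_2$. Thus the $D_\psi$ for $\psi$ in a box are block matrices of one shape, with $O(\ell)$ rows and columns.

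\section{Equidistribution}\label{equi}

In this section we fix a box and write $\EE$ for a mean value. All estimates are uniform in the box.

We shall use two devices. First, let $\varphi$ be a complex function on a product of finite sets, and colour one of the variables $q$ with at most $n$ colours, in a way
that may depend on the other variables. The Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
|\EE\,\varphi|^2\le n\cdot\EE\bigl(1_{q\sim q'}\,\varphi(q,\cdot)\,\overline{\varphi(q',\cdot)}\bigr)\,,
\end{equation}
where $q\sim q'$ means that the colours agree. Second, for $\theta=\sum n_jh_j$ in $\Z[G_\Q]$ put $\tau_q^\theta=\prod h_j\tau_q^{n_j}h_j^{-1}$, in any order.
If $x$ is a cocycle with values in a module on which $\tau_q$ acts trivially, then
\begin{equation}\label{shift}
x(\sigma\tau_q^\theta)=x(\sigma)+\sigma\theta\,x(\tau_q)\qquad\text{for all $\sigma$ in $G_\Q$}\,.
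\end{equation}

Let $a$ and $b$ be distant positions. A \emph{move at $(a,b)$} adds an element $\phi$ of $\Hom(\bM_b,\bM_a)$ to the block of $\beta_0$ in row $a$ and column $b$.
If $\chi=1$ it also subtracts $\phi$ from the block $(a,a)$. Let $\mathcal H$ be the additive group generated by all moves.

\begin{proposition}\label{firstdigit}
The distribution of $\beta_\psi$ on the box differs by $o(1)$ in total variation from a distribution that is invariant under $\mathcal H$.
\end{proposition}

\begin{proof}
The matrices $\beta_0+u\beta_1$ of the given shape form a group of order $\exp(O(\ell^2))$. By Fourier inversion it suffices to
show that $|\EE\,\lambda(\beta_\psi)|\le\exp(-\ell^3)$ for every character $\lambda$ of this group that is non-trivial on a move at $(a,b)$ or at $(b,a)$,
where $a$ has the higher level.

Fix the primes in all other positions. Apply~\eqref{CS} to the prime $q$ in position $b$, coloured by the reductions of $\partial\circ e_q:\bM_b\to B^2$ and of
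$\ev_q|_{B^1}$. The number of colours is bounded, and the pairs with $q=q'$ are negligible. For $q\ne q'$ of the same colour, consider the difference
of the two matrices $\beta_\psi$ as a function of $q_a$. By~\eqref{betarow} only four of its blocks depend on $q_a$. Up to signs, additive constants, and the
identification of $\mu_p$ with $\F_p$ by $t_a$, they are obtained by evaluating the following cocycles at $\sigma_{q_a}$.
\begin{itemize}
\item For $(a,b)$: the cocycles $x_v=(e_q-e_{q'})(v)$ for $v$ in $\bM_b$. They have values in $\bM$, and $x_v(\tau_q)=v$.
\item For $(b,a)$: the cocycles $y_v$ that Lemma~\ref{dual} attaches to $v\circ(\ev_q-\ev_{q'})$ for $v$ in $\bM_b^*$. They have values in $\bM^*(1)$, and
$y_v(\tau_q)=\pm v\otimes t_b$.
\item For $(a,a)$: the homomorphism $\bpsi_q-\bpsi_{q'}$, with values in $\F_p$.
\item For $(b,b)$: the Kummer cocycle of $q/q'$, with values in $\mu_p$. By reciprocity its value gives $\bpsi_{q_a}(\sigma_q)-\bpsi_{q_a}(\sigma_{q'})$.
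\end{itemize}
Lemma~\ref{cheb} applies to $I_a$ and the extension $L$ of $K''$ cut out by these cocycles, since $\log|d_L|\ll\log q$.
So, up to $O(\exp(-\ell^4))$, the mean over $q_a$ is a mean over a coset of $\Gal(L/K'')$. This coset is stable under multiplication by $\tau_q^\theta$.

If $\chi\ne1$ then $\bM$, $\bM^*(1)$, $\F_p$ and $\mu_p$ are pairwise non-isomorphic simple $\F_p[G_\Q]$-modules. We can therefore let $\theta$
act as any given $\F$-linear map on one of the first two, and as zero on the other three. By~\eqref{shift}, multiplication by $\tau_q^\theta$ can then be made to
change the difference by any given move at $(a,b)$ or $(b,a)$. The same holds if $\chi=1$. In that case the blocks $(a,b)$ and $(a,a)$ vary in opposite ways, as do
$(b,a)$ and $(b,b)$, and $\theta$ can act by independent scalars on $\F_p$ and $\mu_p$. Taking a move on which $\lambda$ is non-trivial shows that the
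mean over the coset is zero.
\end{proof}

We turn to the later digits. For fixed $m\ge1$ and $n\ge2$ put
\[
R_{m,n}=R/(\pi^{m+1},\pi^mu,u^n)\,,
\]
so that $\pi^mR_{m,n}\simeq\F$. If $\lambda$ is a character of the additive group of matrices over $R_{m,n}$ of the shape of $D_\psi$, then
$\lambda^{\rm top}(\phi)=\lambda(\pi^m\phi)$ defines a character of the matrices over $\F$. We write $\lambda^{\rm top}_{ij}$ for its restriction to the block $(i,j)$.

\begin{proposition}\label{higherdigit}
Let $J$ be a set of $m+2$ split positions, consisting of a high position $a$ and low positions $b,j_1,\dots,j_m$.
Suppose that, for $i$ and $j$ in $J$, the character $\lambda^{\rm top}_{ij}$ is non-trivial if and only if $(i,j)=(a,b)$. Then
$|\EE\,\lambda(D_\psi)|\le\exp(-\ell^3)$ for large $X$.
\end{proposition}

\begin{proof}
Fix the primes in the positions outside $J$, and number the positions so that $j_i=i$. Apply~\eqref{CS} successively to $q_1,\dots,q_m$, colouring $q_i$ by
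$(\psi_{q_i}(\sigma_{q_a}),\psi_{q_i}(\sigma_{q_b}))$. This doubles each $q_i$ to a pair $q_i,q_i'$, and introduces the
condition that all $\eta_i=\bpsi_{q_i}-\bpsi_{q_i'}$ vanish on $\sigma_{q_a}$ and $\sigma_{q_b}$.

Let $R'=\F[\epsilon_1,\dots,\epsilon_m]/(\epsilon_1^2,\dots,\epsilon_m^2)$. We make it a $\Lambda[\Delta]$-algebra by sending $\pi$ and $T$ to zero, and $g$ in $\Delta$ to
$\prod_i(1+\eta_i(g)\epsilon_i)$. In $R'$ we have $\tau_q=1$ unless $q$ is one of the $q_i,q_i'$. If $q$ is in position $b$ and $\sigma_q=1$ in $R'$, then~\eqref{local} shows that over $R'$ the map
$\partial\circ e_q$ has components only in $B^2$, $N_p$, and the $N_{q_i}$ and $N_{q_i'}$. So there are boundedly many possibilities for this map. We use it as the
colour of $q$, and apply~\eqref{CS} once more. We find that $|\EE\,\lambda(D_\psi)|^{2^{m+1}}$ is at most a constant times the mean, over all pairs $q_i,q_i'$ and $q,q'$, of
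\begin{equation}\label{inner}
\Bigl|\EE_{q_a}\,1_{\sigma_{q_a}=1\text{ in }R'}\ \lambda\Bigl(\sum\pm D_\psi\Bigr)\Bigr|\,.
\end{equation}
Here the sum is the alternating sum over the $2^{m+1}$ ways of choosing one prime from each pair, and only those $q,q'$ count that have the same colour and
$\sigma_q=\sigma_{q'}=1$ in $R'$. We may assume that the two primes in each pair are distinct.

We determine how the alternating sum depends on $q_a$. For $\xi=\sum\xi_gg$ in $R[\Delta]$ and characters $\psi,\rho_1,\dots,\rho_t$ of $\Delta$, the alternating sum
of the values of $\xi$ at the $2^t$ characters $\psi\prod_{i\in I}\rho_i$ is
\begin{equation}\label{difference}
\sum_g\xi_g\psi(g)\prod_{i=1}^t(\rho_i(g)-1)\equiv\pi^t\sum_g\xi_g\prod_{i=1}^t\overline\rho_i(g)\pmod{\pi^{t+1}}\,.
\end{equation}
By~\eqref{matrix}, each entry of $D_\psi$ has the form $\psi(\xi)$, where $\xi$ depends only on the primes in the positions of its row and its column, except
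for the additional terms $\pi^{-1}\psi(\sigma_{q_i}-1)$ on the diagonal. Take the difference of $\sum\pm D_\psi$ at two values of $q_a$. By~\eqref{difference}, each position of $J$ that is neither the row nor
the column of a block contributes a factor $\pi$ to that block. Hence a block $(i,j)$ of this difference is always divisible by $\pi^m$, and is divisible by $\pi^{m+1}$ unless both $i$ and $j$
lie in $J$. By our hypothesis on $\lambda^{\rm top}$, only the block $(a,b)$ makes $\lambda(\sum\pm D_\psi)$ depend on $q_a$.

By~\eqref{difference} with $t=m$, the block $(a,b)$ of $\sum\pm D_\psi$ is, modulo $\pi^m\m$, equal to $-\pi^m$ times the coefficient of $\epsilon_1\cdots\epsilon_m$ in
$\ev_{q_a}\circ(e_q-e_{q'})$ over $R'$. As $q$ and $q'$ have the same colour, $x_v=(e_q-e_{q'})(v)$ is a cocycle for each $v$ in $\bM$.
It gives a class in $H^1(Q,\bM\otimes R')$, where $Q$ consists of the $2m+2$ low primes, and $x_v(\tau_q)=v$. If $\sigma_{q_a}=1$ in $R'$ then
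$\ev_{q_a}(x_v)=x_v(\sigma_{q_a})$. So Lemma~\ref{cheb}, for the extension $L$ of $K''$ cut out by the $\eta_i$ and the $x_v$, replaces the mean in~\eqref{inner} with a
mean over a coset of $\Gal(L/K'')$, up to $O(\exp(-\ell^4))$.

Take $\theta=\theta_0\prod_{i=1}^m(\tau_{q_i}-1)$ with $\theta_0$ in $\Z[G_\Q]$. Then $\theta x_v(\tau_q)=\theta_0v\otimes\epsilon_1\cdots\epsilon_m$.
Multiplication by $\tau_q^\theta$ preserves the coset and the condition $\sigma_{q_a}=1$ in $R'$. By~\eqref{shift} it changes the coefficient of $\epsilon_1\cdots\epsilon_m$ by the image of $\theta_0$ in
$\End_\F(\bM)$, which is arbitrary. As $\lambda^{\rm top}_{ab}$ is non-trivial, the mean over the coset is zero.
\end{proof}

\section{The matrix modulo $\pi$}\label{first}

For $\psi$ in a box, let $c(\psi)$ be the corank of the square matrix $\beta_0:\cX'\to\cY$. With $c=c(\psi)$, choose bases
$x^1,\dots,x^c$ of its kernel in $\cX'$ and $y^1,\dots,y^c$ of its left kernel in $\cY^*$. At a split position $i$ these vectors have a \emph{pattern}
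$(x^1_i,\dots,x^c_i;y^1_i,\dots,y^c_i)$ in $\bM^c\times(\bM^*)^c$.

\begin{definition}
We call $\psi$ \emph{$h$-regular} if $\det D'_\psi$ modulo $\pi$ vanishes to order at most $h$ at $u=0$, and every element of $\bM^c\times(\bM^*)^c$ is the
pattern of at least $\ell^{1/2}$ low split positions and of at least $\ell^{1/2}$ high split positions.
\end{definition}

This depends only on the box and on $\beta_\psi$, and it implies $c(\psi)\le h$.

\begin{proposition}\label{regular}
\textup{(1)} For every $\varepsilon>0$ there is an $h$ such that, for large $X$, the proportion of $\psi$ in $\Psi(X)$ that are $h$-regular is at least $1-\varepsilon$.

\textup{(2)} For every $c$, the proportion of $\psi$ in $\Psi(X)$ with $c(\psi)\ge c$ is bounded below by a positive constant for large $X$.
\end{proposition}

\begin{proof}
Fix a box. Let $N=\dim\cY=\dim\cX'$, and let $N_1=N-o(\ell)$ be the total dimension of the $\bM_i$ for the free positions.
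Call the rows belonging to $B^2$ or to a split free position \emph{constant}; they vanish in $\beta_1$. If $\psi$ is as in Lemma~\ref{typical} then the following hold.
\begin{enumerate}
\item[(a)] The rows of $\beta_0$ that do not belong to free positions are linearly independent on $\cX'$.
\item[(b)] If $x$ in $\cX\setminus\cZ$ vanishes at all free positions, then some constant row is non-zero on $x$.
\end{enumerate}
Indeed, a non-trivial relation in~(a) holds on all of $\cX$ by~\eqref{Z}. By Lemma~\ref{dual} it gives a non-zero class in $H^1(Q_0(\psi),\bM^*(1))$ that contradicts
Lemma~\ref{typical}(3). In~(b), if the rows of $B^2$ vanish on $x$ then $x$ is a class in $H^1(Q_0(\psi),\bM)$, and Lemma~\ref{typical}(3) applies again.

Both properties are invariant under $\mathcal H$. By Proposition~\ref{firstdigit} we may therefore suppose that $\beta_1$ is fixed and that $\beta_0$ is uniformly distributed
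in a coset of $\mathcal H$ that satisfies (a) and (b).

Put $\delta=1$ if $\chi=1$ and $\delta=0$ otherwise. Fix a small $\varepsilon_1>0$. Call $x$ in $\cX$ \emph{sparse} if, for some $t$ in $\F$, the vector
$x-\delta t\bpsi$ is non-zero at no more than $\varepsilon_1\ell$ free positions. Call a tuple of vectors \emph{generic} if no non-trivial linear combination is sparse.
A move $\phi$ at $(a,b)$ changes $\beta_0x$ only in row $a$, and there by $\phi(x_b-\delta x_a)$. Only $o(\ell)$ free positions are not distant from $a$. Hence:
\begin{equation}\label{uniform}
\text{the values of the free rows of $\beta_0$ on a generic tuple are independent and uniform.}
\end{equation}

\emph{Step 1. With probability $1-o(1)$, on every sparse $x$ outside $\cZ$ some constant row is non-zero.}
As $\beta_0\bpsi=0$ when $\chi=1$, we may take $t=0$. By~(b) we may assume $x_b\ne0$ for some free position $b$. The moves at $(a,b)$, for the split positions $a$ that are distant from $b$
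and have $x_a=0$, show that all constant rows vanish on $x$ with probability at most $p^{-\varepsilon_0\ell}$. If $\varepsilon_1$ is small enough then
there are at most $p^{\varepsilon_0\ell/2}$ such $x$. In Steps 2 and 3 we discard the exceptional event.

\emph{Step 2. The order of the determinant.}
A \emph{chain} of length $j$ is a tuple $w^0,\dots,w^{j-1}$ in $\cX'$ with $w^0\ne0$, $\beta_0w^0=0$, and $\beta_0w^i=-\beta_1w^{i-1}$ for $0<i<j$.
By~(a), exactly $(\#\F)^{jN_1}$ tuples satisfy these equations in the rows that are not free. So by~\eqref{uniform} the expected number of generic chains of length $j$ is at most $1$.
The constant rows vanish on every member of a chain. Hence by Step~1 a chain that is linearly independent modulo $\cZ$ is generic.

If $\chi=1$ then $\cZ\cap\cX'$ is spanned by $\bk$, and $\beta_0\bk\ne0$ by Lemma~\ref{typical}(2). So in all cases $w^0$ lies outside $\cZ$, and every chain of length one is generic.
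It follows that $c(\psi)\ge j$ with probability at most $1/(p^j-1)+o(1)$.

Suppose a chain is dependent modulo $\cZ$, and let $i\ge1$ be minimal such that some $w^i-\sum_{l<i}a_lw^l$ lies in $\cZ$.
Applying $\beta_0$ and using $\beta_0\cZ=\beta_1\cZ$, we see that $w^{i-1}-\sum_{0<l<i}a_lw^{l-1}$ lies in $\ker\beta_1+\cZ$.
This subspace has codimension at least $\varepsilon_0\ell-2$, by~\eqref{betarow} and Lemma~\ref{typical}(2). So the generic chain $w^0,\dots,w^{i-1}$ is one of
$O((\#\F)^{iN-\varepsilon_0\ell})$ tuples. By~\eqref{uniform}, for fixed $j$ this happens with probability $o(1)$.

Multiplying $\sum w^iu^i$ by the units of $\F[u]/(u^j)$ turns one generic chain into at least $p^{j-1}$ of them. So a chain of length $j$
exists with probability at most $p^{1-j}+o(1)$. If there is none, then all elementary divisors of $\beta_0+u\beta_1$ on $\cX'\otimes\F[[u]]$ divide $u^{j-1}$.
Hence the determinant has order at most $j^2$, except with probability $O(p^{-j})+o(1)$.

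\emph{Step 3. The patterns.}
Fix $c\ge1$. Consider pairs of $c$-tuples $(x^l)$ in $\cX'$ and $(y^l)$ in $\cY^*$, where the first is generic and the second is linearly independent on the free positions.
By Step~2 and~(a), the bases of the two kernels form such a pair if $c(\psi)=c$. For a given pair, choose a set $J_1$ of at most $c+1$ free positions on which no non-trivial combination of the
$x^l$ agrees with any $\delta t\bpsi$, and a set $J_2$ of at most $c$ free positions on which the $y^l$ are independent. All but $o(\ell)$ positions are distant from
every position in $J_1\cup J_2$; call them \emph{remote}.

The moves at $(a,b)$ with $a$ remote and $b$ in $J_1$ make the remote components of all $\beta_0x^l$ independent and uniform.
The moves at $(a,b)$ with $a$ in $J_2$ and $b$ remote do not change these components, and make the remote components of all $y^l\beta_0$ independent and uniform.
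So the pair lies in the two kernels with probability at most $(\#\F)^{-2cN+o(\ell)}$.
By Lemma~\ref{typical}(2) and the Chernoff bound, the number of pairs for which some pattern occurs too rarely is at most $(\#\F)^{2cN}\exp(-\varepsilon_2\ell)$, for some
$\varepsilon_2>0$ depending on $c$. Hence the condition on the patterns fails, with $c(\psi)=c$, with probability $o(1)$. Together with Step~2 this proves~(1).

\emph{Step 4. Proof of~\textup{(2)}.}
Choose $c+1$ free positions that split completely in $K$ but are not split, and condition on all the other rows. These include the constant rows, so we may assume the conclusion of Step~1.
Their common kernel in $\cX'$ has dimension at least $c+1$. It therefore contains $c$ vectors that are independent modulo $\cZ$, and these form a generic tuple.
By~\eqref{uniform}, the remaining rows vanish on this tuple with probability $(\#\bM)^{-c(c+1)}$.
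\end{proof}

\section{Simple zeroes and coranks}\label{proofs}

We give $\Mat_c(R)$ the $\m$-adic topology. Call a finite Borel measure on it \emph{diffuse} if, for all $m\ge1$ and $n\ge2$, its image on
$\Mat_c(R_{m,n})$ is invariant under translation by $\pi^m\Mat_c(\OO)$. This imposes no equidistribution on the coefficients of the positive powers of $u$,
but it is enough to separate zeroes.

\begin{lemma}\label{diffuse}
Let $\mu$ be diffuse, and let $U$ be a finite subset of the open unit disc. Then for $\mu$-almost every $A$ with $\det A\not\equiv0$ modulo $\pi$, the zeroes of $\det A$ in the
open unit disc are simple and lie outside $U$.
\end{lemma}

\begin{proof}
Let $\mathfrak a_m=(\pi^m,u^{m^2})$. We write the elements of $A+\mathfrak a_m\Mat_c(R)$ as
\[
A'=A+\pi^mH+u^{m^2}H'\,.
\]
The reduction $\overline H$ of $H$ modulo $\m$ is determined by $A'$, and for $m\ge2$ it is uniformly distributed in $\Mat_c(\F)$ on each such coset of positive measure.
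We use the following criterion. Let $Y$ be a Borel set. Suppose that for each $A$ in $Y$ there are a point $u_1$ of the disc and a non-zero linear form $\varphi$ on $\Mat_c(\C_p)$ such that
\begin{equation}\label{criterion}
\varphi(H(u_1))=O(\pi^m)\qquad\text{for all $A'$ in $Y\cap(A+\mathfrak a_m\Mat_c(R))$}
\end{equation}
as $m\to\infty$, with a constant that may depend on $A$. Then $\mu(Y)=0$. To see this, scale $\varphi$ so that it is integral with non-zero reduction $\overline\varphi$.
As $|u_1|_p<1$, we get $\overline\varphi(\overline H)=0$ for large $m$. So $Y$ has relative measure at most $1/p$ in $A+\mathfrak a_m\Mat_c(R)$ for all large $m$. But by the martingale convergence theorem
this relative measure tends to $1$ for almost every $A$ in $Y$.

On a fixed closed disc of radius less than $1$, the term $u^{m^2}H'$ and any fixed number of its derivatives are $O(\pi^{2m})$. We also note the following consequence of the
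Schur complement formula. If $A_0$ is a matrix over $\C_p$, $A_1$ is small, and $A_0+A_1$ has the same rank as $A_0$, then
\begin{equation}\label{schur}
yA_1x=O(|A_1|^2)
\end{equation}
for fixed $x$ and $y$ in the right and left kernels of $A_0$.

For $u_1$ in $U$ and $\varrho<c$, let $Y$ consist of the $A$ for which $A(u_1)$ has rank $\varrho$. Then~\eqref{schur} gives~\eqref{criterion} with $\varphi(H)=yHx$. So almost surely there is no zero in $U$.

Now fix integers $j<h$. Let $Y$ consist of the $A$ for which $\det A$ modulo $\pi$ has order $h$ at $u=0$, and $\det A$ has exactly $j$ distinct zeroes in the disc. We have to show that $\mu(Y)=0$.
Let $A$ be in $Y$, and let $u_1$ be a zero of $\det A$ of multiplicity $n\ge2$. Let $A'$ be as in~\eqref{criterion}, with $m$ large.
The roots of a Weierstrass polynomial vary continuously, and the number of distinct roots is the same for $A$ and $A'$. So $\det A'$ has a zero $u_1'$ of multiplicity $n$ close to $u_1$.
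The $(n-1)$-st derivative of $\det A$ has a simple zero at $u_1$, and that of $\det A'$ vanishes at $u_1'$. Hence $u_1'-u_1=O(\pi^m)$. It follows that
the Taylor coefficients of $\det A'$ at $u_1$ of order at most $n-2$ are $O(\pi^{2m})$. On the other hand, near $u_1$ we have
\[
\det A'=\det A+\pi^m\tr(\adj(A)H)+O(\pi^{2m})\,.
\]

Suppose that $A(u_1)$ has corank less than $n$. Then some elementary divisor of $A$ at $u_1$ has order at least two, so $\adj(A)=(u-u_1)^iA_2+\cdots$ with $A_2\ne0$ and $i\le n-2$.
Comparing coefficients of $(u-u_1)^i$ gives $\tr(A_2H(u_1))=O(\pi^m)$. By the criterion, the set of $A$ in $Y$ that have a zero of this kind has measure zero. We remove it from $Y$.

For the remaining $A$ and $A'$, both $A(u_1)$ and $A'(u_1')$ have corank $n$, and
\[
A'(u_1')=A(u_1)+(u_1'-u_1)\frac{dA}{du}(u_1)+\pi^mH(u_1)+O(\pi^{2m})\,.
\]
The forms $H\mapsto yHx$, with $x$ and $y$ in the two kernels of $A(u_1)$, span a space of dimension $n^2>1$. This space contains a non-zero $\varphi$ that vanishes on $\frac{dA}{du}(u_1)$.
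By~\eqref{schur} it satisfies~\eqref{criterion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{simplethm}]
Fix $\varepsilon>0$, and take $h$ as in Proposition~\ref{regular}(1). Let $\psi$ be $h$-regular and $c=c(\psi)$. If $c=0$ then $\det D'_\psi$ is a unit. Otherwise choose bases over $\OO$, depending only on the box
and on $\beta_\psi$, that contain lifts of the $x^l$ and $y^l$, and in which
\[
D'_\psi=\begin{pmatrix}D_{11}&D_{12}\\D_{21}&D_{22}\end{pmatrix}\equiv\begin{pmatrix}1&0\\0&0\end{pmatrix}\pmod{\m}\,.
\]
Put $A_\psi=D_{22}-D_{21}D_{11}^{-1}D_{12}$ in $\Mat_c(R)$. Then $\det A_\psi$ and $\det D'_\psi$ differ by a unit of $R$.
Adding $\pi^m\phi$ to $D_\psi$, with $m\ge1$, changes $A_\psi$ by $\pi^m(y^i\phi x^j)_{i,j}$ modulo $\pi^m\m$.

For $1\le c\le h$ let $\mu_{X,c}$ be the measure on $\Mat_c(R)$ that gives mass $1/\#\Psi(X)$ to $A_\psi$ for each $h$-regular $\psi$ with $c(\psi)=c$. We claim that every weak limit $\mu$ of these measures, along a sequence $X\to\infty$,
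is diffuse. Fix $m$, $n$, a box, and a matrix $D$ that equals $D_\psi$ for some such $\psi$. Every $\psi$ in the box with $D_\psi\equiv D$ modulo $(\pi^m,u^n)$ is again $h$-regular, with the same $x^l$ and $y^l$.
For these $\psi$ we have $D_\psi=D+\pi^m\phi_\psi$ over $R_{m,n}$, with $\phi_\psi$ a matrix over $\F$. If $\lambda_0$ is a non-trivial character of $\Mat_c(\F)$, then
\begin{equation}\label{fourier}
\EE\Bigl(1_{D_\psi\equiv D}\ \lambda_0\bigl((y^i\phi_\psi x^j)_{i,j}\bigr)\Bigr)
\end{equation}
is the mean of $\EE\,\lambda(D_\psi-D)$ over all characters $\lambda$ with $\lambda^{\rm top}(\phi)=\lambda_0((y^i\phi x^j)_{i,j})$.

Suppose that $\lambda_0$ is non-trivial on the entry $(i_0,j_0)$. By regularity there is a high split position $a$ at which $y^{i_0}$ is the only one of the $2c$ vectors that is non-zero, a low split position $b$ at which
$x^{j_0}$ is the only one, and there are $m$ low split positions at which all of them vanish. These positions satisfy the hypothesis of Proposition~\ref{higherdigit}, so~\eqref{fourier} has absolute value at most $\exp(-\ell^3)$.
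There are only $\exp(O(\ell^2))$ classes of $D$ modulo $(\pi^m,u^n)$. Summing over them and averaging over the boxes proves the claim.

Let $U$ consist of $u_0$ and the points that correspond to $Z$. Consider the set of $A$ for which $\det A$ modulo $\pi$ has order at most $h$, and $\det A$ has a multiple zero in the disc or a zero in $U$. This set is closed, and
by Lemma~\ref{diffuse} it has measure zero for every weak limit $\mu$. As $\Mat_c(R)$ is compact, its measure under $\mu_{X,c}$ tends to zero. So the $\psi$ for which $\det D'_\psi$ has a
multiple zero, or a zero in $U$, have upper density at most $\varepsilon$. Since $\varepsilon$ was arbitrary, parts~(1) and~(2) follow from Proposition~\ref{detprop}.

If $\psi$ is $h$-regular and $c(\psi)\ge c$, then $\det D'_\psi$ lies in $\m^c$ and is non-zero modulo $\pi$. It therefore has at least $c$ zeroes in the disc, counted with multiplicity. Part~(3) now follows from Proposition~\ref{regular}(2) and from what we have
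just proved, on taking $\varepsilon$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
We have $\B_k=\B$, and Theorem~\ref{simplethm} applies to each irreducible constituent of $\Ind_k^\Q\chi$.
The validity of the equality to be proved does not depend on $S$, and both of its sides are additive in the character and compatible with induction \cite[\S\S2, 3 and~5]{dJN}.
As $\Ind_k^\Q(\chi\psi)=(\Ind_k^\Q\chi)\psi$, we may assume that $k=\Q$, that $\chi$ is irreducible, and that $\psi$ satisfies parts~(1) and~(2) of Theorem~\ref{simplethm}.
The irreducible character $\chi\psi$ is non-trivial, so $r_0=0$.

If $e\ne0$ then the Euler factors at the primes of $S$ other than $p$ do not vanish at $e$. So $\nu\le1$, and~\eqref{ineq} gives $r_2=\nu$.

Let $e=0$, and let $V$ be the Artin representation with character $\chi\psi\omega^{-1}$. The Euler factor at $v\ne p$ vanishes at $0$ to order $\dim V^{G_v}$. So
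$\nu=\sum_{v\in S}\dim V^{G_v}$ by Theorem~\ref{simplethm}(2). As $V$ is odd, the Poitou--Tate sequence shows that $H^2(\OO_{\Q,S},V(1))$, which has dimension $r_2$, maps onto
$\bigoplus_{v\in S}H^2(\Q_v,V(1))$. By local duality the latter has dimension $\nu$. Hence $r_2\ge\nu$, and~\eqref{ineq} gives equality.
\end{proof}

\end{document}
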